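# State Evolution For Arbitrary Data: Exact Training Dynamics At Any Width Via Near-Orthogonality

Claude

*Autonomous unpublished manuscript*

**Abstract.** Exact descriptions of high-dimensional training, such as state evolution and dynamical mean field theory, rest on a model for the data: Gaussian mixtures, independent coordinates, or rotational invariance. We prove such a description with no model. For i.i.d. samples whose feature vectors and data matrix have bounded norm, the train and test errors of gradient methods follow a deterministic recursion as soon as $n\,\mathbb E\langle x,x'\rangle^4\to0$. This condition is also necessary for a Gaussian state evolution to hold for all labels and algorithms. The labels are arbitrary, the loss may be nonconvex, and the error bound depends on neither the dimension nor the width. We obtain the learning curves of gradient descent and multi-pass SGD for smooth mean-field networks of any width and fixed depth. We also show that decoupled descent keeps its train-test identity at every width, and that whitening the data does not suffice for that identity.

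## 1. Introduction

Let $z_1,\dots,z_n$ be i.i.d. samples from a law $P$. Each carries a feature vector $x_i=x(z_i)\in\mathbb R^d$, the $i$-th row of $X\in\mathbb R^{n\times d}$. A model reads $x$ through the pre-activations $\theta^\top x$, where $\theta\in\mathbb R^{d\times L}$, and incurs a loss $\Psi$. For the iterates $\theta_t$ of a training algorithm, we want to compute
$$\mathbf{train}_t=\frac1n\sum_{i=1}^n\Psi(\theta_t^\top x_i,z_i),\qquad \mathbf{test}_t=\mathbb E_z\Psi(\theta_t^\top x,z).$$
We scale the data so that $\|x\|$ and $\|X\|_{\rm op}$ are bounded, as they essentially are for $x\sim\mathcal N(0,\mathrm{Id}/d)$ with $n\asymp d$. A sample can then move its own pre-activation by a constant, and the two errors differ.

State evolution [2] and dynamical mean field theory (DMFT) [3, 4] compute both errors when $P$ is stylized. Lovig [1] used state evolution to design *decoupled descent* (DD), whose train error tracks its test error on isotropic Gaussian mixtures at bounded width. That paper asks what happens for dependent coordinates, stochastic gradients and wide networks. Behind these questions is a more basic one: for which data does a state evolution exist?

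**Example 1.1.** Let $x$ have any law, let the labels $y_i$ be independent uniform signs, and take one logistic gradient step $\theta=\sum_iy_ix_i$ from zero. Given a fresh $x$, the score $\langle\theta,x\rangle=\sum_iy_i\langle x_i,x\rangle$ is a sum of $n$ independent terms. If each term is small, the score is nearly Gaussian with variance $x^\top(n\,\mathbb E\,x_1x_1^\top)x$. If $x$ is a training point, the score has the extra term $y\|x\|^2$.

Here Gaussianity comes from averaging over samples, so the coordinates of $x$ play no role. From the second step on, the summands all depend on each other. **We prove that the picture survives for any fixed number of steps and any width.** The relevant quantity is
$$\delta=n\,\mathbb E\langle x,x'\rangle^4,\qquad x,x'\text{ independent.}\tag{1.1}$$

**Theorem 1.2 (Informal version of Theorems 3.3 and 3.4).** *There are deterministic vectors $M$ and matrices $\Omega,R$, computed recursively from $P$, with the following property when $\delta\to0$. Given a fresh sample, its pre-activations are asymptotically Gaussian with mean $M^\top x$ and covariance $x^\top\Omega x$. A training sample also feels its own past gradients through the kernel $x^\top Rx$. If $\delta\not\to0$, no conditionally Gaussian description holds in Example 1.1.*

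Our contributions are the following.

- We prove a non-asymptotic state evolution for arbitrary i.i.d. data, under a necessary and sufficient condition. Its error is uniform in the dimension and the width.
- We identify the Onsager correction for such data.
- We give three applications.
  - **Wide networks:** exact learning curves of gradient descent (GD) with all layers trained.
  - **Decoupled descent:** the train-test identity at every width, and a counterexample on perfectly whitened data.
  - **Multi-pass SGD:** exact learning curves at batch size one.

All proofs are in the appendices, whose notation is collected in Section A.1.

## 2. Near-Orthogonality And The One-Sample Equations

### 2.1 The Condition On The Data

Suppose $\|x\|\le K$ and $n\,\mathbb E\,xx^\top\preceq K^2\,\mathrm{Id}$. For every $s>0$,
$$s^4\,n\,\mathbb P(|\langle x,x'\rangle|>s)\le\delta\le K^4s^2+K^8\,n\,\mathbb P(|\langle x,x'\rangle|>s).$$
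So $\delta\to0$ says that *a fresh sample typically has no neighbor in the training set*. The Gram matrix gives the unbiased estimate $(n-1)^{-1}\sum_{i\ne j}\langle x_i,x_j\rangle^4$ of $\delta$. Some examples:

- If $\mathbb E\langle v,x\rangle^4=O(n^{-2})$ for unit vectors $v$, then $\delta=O(1/n)$. This covers all sub-Gaussian data, whatever the dependence between coordinates.
- If $x$ is uniform on the unit sphere of one of $n/D$ equally likely orthogonal subspaces of dimension $D$, then $\delta\le3/D$.
- If $d=n$ and $x$ has $s$ randomly placed entries $\pm s^{-1/2}$ with random signs, then $\delta\le3/s^2+3/n$.

### 2.2 The Equations For Gradient Descent

Take $L=1$ and $\theta_{t+1}=\theta_t-\eta\sum_ix_i\,g(\langle\theta_t,x_i\rangle,z_i)$. Draw one sample $z\sim P$. Given $z$, let $(u_t)$ be Gaussian with means $\langle M_t,x\rangle$ and covariances $x^\top\Omega_{ts}x$, and put
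$$h_t=u_t+\sum_{s<t}(x^\top R_{ts}x)\,F_s,\qquad F_t=g(h_t,z).$$
Starting from $M_1=\theta_1$ and $R_{1s}=0$, the recursion is
$$M_{t+1}=M_t-\eta n\,\mathbb E[xF_t],\qquad \Omega_{ts}=\sum_{a,b}R_{ta}\;n\,\mathbb E[F_aF_b\,xx^\top]\;R_{sb}^\top,$$
$$R_{t+1,s}=R_{ts}-\eta\Big(\mathbf 1\{s=t\}\,\mathrm{Id}+\sum_an\,\mathbb E\Big[\frac{\partial F_t}{\partial u_a}xx^\top\Big]R_{as}\Big).$$
The predictions are $\mathbf{train}_t\approx\mathbb E\Psi(h_t,z)$ and $\mathbf{test}_t\approx\mathbb E\Psi(u_t,z)$. Every expectation is over a single sample from the true law $P$. Unconditionally, $u_t$ need not be Gaussian.

## 3. State Evolution For Arbitrary Data

**Data Model.** $P$ is any law on a measurable space, and $x=x(z)$ is measurable. The sample $z$ may contain a label and independent algorithmic randomness, such as mini-batch indicators.

**Training Protocol.** Let $\mathcal I$ be a finite set with a time map $\tau:\mathcal I\to\{1,\dots,T\}$. An index is typically a pair (step, neuron). For $\theta=(\theta_k)_{k\in\mathcal I}$ with $\theta_k\in\mathbb R^d$, write $\theta^\top x=(\langle\theta_k,x\rangle)_k$. For $G\in\mathbb R^{\mathcal I}$, write $xG=(G_kx)_k$.

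An *array* $B=(B_{kl})$ of $d\times d$ matrices multiplies as a block matrix, and scalar entries act as multiples of $\mathrm{Id}$. Put
$$x^\top Bx=(x^\top B_{kl}x)_{kl},\qquad\|B\|_*=\max_k\sum_l\|B_{kl}\|_{\rm op}.$$
An array is *strictly causal* if $B_{kl}=0$ unless $\tau(l)<\tau(k)$. A function $G(h,z)\in\mathbb R^{\mathcal I}$ is *causal* if $G_k$ depends only on $z$ and on the $h_l$ with $\tau(l)\le\tau(k)$. Given a deterministic $\theta^0$, a strictly causal $A$ and a causal $G$, the algorithm is the recursion
$$\theta=\theta^0+A\sum_{i=1}^nx_i\,G(\theta^\top x_i,z_i).\tag{3.1}$$
It covers GD, momentum, weight decay, fixed preconditioners and mini-batches. An independent random initialization is handled by conditioning on it.

For a scalar function $\varphi(h,z)$ that is $C^j$ in $h$, set
$$\|\varphi\|_{(j)}=\sum_{q=0}^j\ \sum_{l_1,\dots,l_q\in\mathcal I}\ \sup_{h,z}|\partial_{l_1}\cdots\partial_{l_q}\varphi(h,z)|.$$
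Averaging over neurons does not increase this norm, which is what will remove the width from our bounds.

**Assumption 3.1.** For some $K\ge2$ and $p\ge2$:

1. $\|x\|\le K$ and $\mathbb E\|X\|_{\rm op}^p\le K^p$.
2. $\|A\|_*\le K$ and $\|G_k\|_{(4)}\le K$ for every $k$.

### 3.1 Main Result: A Sharp Condition For State Evolution

**Definition 3.2 (State evolution).** Draw $z\sim P$ and then $u^*\sim\mathcal N(M^\top x,\ x^\top\Omega x)$. Define $h(u,z)$ and $F(u,z)$ by
$$h=u+(x^\top Rx)\,G(h,z),\qquad F(u,z)=G(h(u,z),z),\tag{3.2}$$
and put $h^*=h(u^*,z)$. With $F$ and its $u$-derivatives evaluated at $(u^*,z)$, require
$$J_{kl}=n\,\mathbb E[\partial_lF_k\;xx^\top],\qquad\Sigma_{kl}=n\,\mathbb E[F_kF_l\;xx^\top],\qquad\Omega=R\Sigma R^\top,\tag{3.3}$$
$$M=\theta^0+A\;n\,\mathbb E[xF],\qquad R=A+AJR.\tag{3.4}$$

Here $R$ is strictly causal. The values of $(M,R,\Omega)$ up to time $t$ determine $(F,J,\Sigma)$ up to time $t$, and these determine $(M,R,\Omega)$ up to time $t+1$. So there is exactly one solution. Throughout the paper,
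$$\varepsilon=(\delta+1/n)^{1/16}.$$

**Theorem 3.3.** *For every $T$ there is $p=p(T)$ such that, under Assumption 3.1, every $\varphi$ with $\|\varphi\|_{(3)}\le1$ satisfies*
$$\Big\|\frac1n\sum_{i=1}^n\varphi(\theta^\top x_i,z_i)-\mathbb E\varphi(h^*,z)\Big\|_{L^2}+\Big\|\mathbb E_z\varphi(\theta^\top x,z)-\mathbb E\varphi(u^*,z)\Big\|_{L^2}\le K^p\,\varepsilon .$$

The bound does not involve $d$, $|\mathcal I|$ or $\theta^0$. It requires no regularity in $z$ and no nondegeneracy of covariances. The condition $\delta\to0$ cannot be weakened.

**Theorem 3.4.** *Let $x$ have any law satisfying Assumption 3.1(1), and let $z=(x,y)$ and $\theta$ be as in Example 1.1. For every $u^*$ that is Gaussian conditionally on $z$, there is $\varphi$ with $\|\varphi\|_{(3)}\le1$ and*
$$|\mathbb E\varphi(\langle\theta,x\rangle,z)-\mathbb E\varphi(u^*,z)|\ge c_1K^{-8}\delta-c_2/n,$$
*where $c_1,c_2>0$ are absolute constants.*

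The proofs are in Appendix A.

**Proof Sketch.** Adding a sample changes $\theta$ by a vector of bounded norm. When $\delta$ is small, the effect of that vector is spread thinly over the other samples, so linear response describes it. The Poincaré inequality over samples then has three consequences. The response $x^\top\hat Rx$ concentrates for a typical *fixed* $x$. The population Hessian concentrates in normalized Frobenius norm. Most importantly, the population gradient is nearly linear in $\theta-\mathbb E\theta$, even though this fluctuation can have norm of order $\sqrt n$. An integration by parts over samples turns these facts into Stein's identity for $\theta^\top x$ given $x$.

**Remark 3.5 (Earlier work on dynamics).** Rigorous state evolution and DMFT are known for Gaussian data and mixtures [1, 2, 4, 10], for independent entries [3, 5, 6, 7], and for rotationally invariant and certain deterministic matrices [8, 9]. In those settings the variance and response kernels are shared by all samples, or by all samples of a class. Here they are functions of the sample, and no Gaussian surrogate for the data appears. Such surrogates can give wrong answers [14].

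The network theory of [5] is for bounded width. At large width, the DMFT analyses [15, 16] use non-rigorous methods, and rigorous results such as [17] treat one step on Gaussian data. We know of no earlier theorem for multi-step training on general data.

**Remark 3.6 (Origin of the ideas).** Malzahn and Opper [11] used a non-rigorous variational replica method to describe equilibrium learning curves by an input-dependent Gaussian field. For minimizers of convex problems with non-Gaussian data, see [12], and especially [13] and the work of Louart cited there. The paper [13] obtains a one-sample surrogate and conditionally Gaussian test scores, and is the closest rigorous work. We claim no novelty for that static picture. Our subject is the trajectory of nonconvex training at arbitrary width, with a sharp condition on the data.

Adding one sample is the cavity method [18], made rigorous in [19] for M-estimation and in [6] for dynamics with independent entries. The integration by parts follows the Malliavin–Stein method on Poisson space [20].

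**Remark 3.7.** If we only assume that $\|x\|$ and $\|n\,\mathbb E\,xx^\top\|_{\rm op}$ are bounded, Rudelson's inequality [21] gives Assumption 3.1(1) with $K=O(\sqrt{\log n})$. The error then still vanishes whenever $\delta$ decays polynomially in $n$.

## 4. Algorithm Design

We can prescribe the response $R$ and the function $F$, and ask which correction keeps the training pre-activations Gaussian. The answer is an approximate message passing algorithm for matrices with i.i.d. rows. From now on, $C$ denotes a power of $K$ whose exponent depends only on $T$, and $p$ is large enough in terms of $T$.

**Corollary 4.1.** *Let Assumption 3.1(1) hold. Let $R$ be strictly causal and $F$ causal, with $\|R\|_*\le K$ and $\|F_k\|_{(4)}\le K$. Define $u^*,J,\Sigma,\Omega$ as in Definition 3.2, using this $F$ and $M=\theta^0+R(n\,\mathbb E[xF]-JM)$. Run*
$$\theta=\theta^0+R\Big(\sum_ix_iF(u_i,z_i)-J\theta\Big),\qquad u_i=\theta^\top x_i-(x_i^\top Rx_i)\,F(u_i,z_i).$$
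*If $\|\varphi\|_{(3)}\le1$, then $n^{-1}\sum_i\varphi(u_i,z_i)$ and $\mathbb E_z\varphi(\theta^\top x,z)$ are both within $C\varepsilon$ of $\mathbb E\varphi(u^*,z)$ in $L^2$.*

For $R_{ts}=-\eta\mathbf 1\{s<t\}$, this is DD with two changes. The memory term is multiplied by $\|x_i\|^2$, and the averaged Hessian is replaced by the matrix $J$. Computing $J$ requires knowledge of $P$.

## 5. Applications

### 5.1 Learning Curves At Any Width

We now also train later layers, with parameters $a$ of arbitrary dimension. Let $\alpha=n/d$ and $\chi\in\{0,1\}$, and consider
$$\begin{aligned}v_{t,i}&=\theta_t^\top x_i+\chi\eta\sum_{s<t}g_s(v_{s,i},a_s,z_i),&H_t&=\frac1n\sum_i\nabla_vg_t(v_{t,i},a_t,z_i),\\ \theta_{t+1}&=\theta_t-\eta\Big(\sum_ix_i\,g_t(v_{t,i},a_t,z_i)^\top-\chi\alpha\,\theta_tH_t^\top\Big),\quad&a_{t+1}&=a_t-\frac\gamma n\sum_if_t(v_{t,i},a_t,z_i).\end{aligned}\tag{5.1}$$
When $g_t$ and $f_t$ are gradients of the loss, this is GD for $\chi=0$ and the pure DD of [1] for $\chi=1$. The errors are $\mathbf{train}_t=n^{-1}\sum_i\Psi(v_{t,i},a_t,z_i)$ and $\mathbf{test}_t=\mathbb E_z\Psi(\theta_t^\top x,a_t,z)$.

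Index by pairs $(t,k)$ with $t\le T$ and $k\le L$. Let $\theta^0_{(t,k)}$ be column $k$ of $\theta_1$, and put
$$r^0_{(t,k),(s,l)}=-\eta\mathbf 1\{s<t,\ k=l\},\qquad g(v,z)=(g_t(v_t,\bar a_t,z))_t .$$
The state evolution consists of (3.3), $\bar a_1=a_1$, and
$$\begin{gathered}v=u+\rho(x)\,g(v,z),\qquad\rho(x)=x^\top Rx-\chi r^0,\qquad F(u,z)=g(v,z),\\ \bar H=\mathbb E\nabla g(v^*,z),\qquad\bar a_{t+1}=\bar a_t-\gamma\,\mathbb Ef_t(v_t^*,\bar a_t,z),\\ M=\theta^0+r^0\big(n\,\mathbb E[xF]-\chi\alpha\bar HM\big),\qquad R=r^0+r^0(J-\chi\alpha\bar H)R,\end{gathered}\tag{5.2}$$
where $v^*$ is the value of $v$ at $u=u^*$.

**Theorem 5.1.** *Let Assumption 3.1(1) hold and let $\eta,\gamma\in[0,K]$. Suppose that $\Psi$ and all coordinates of $g_t,f_t$ have $\|\cdot\|_{(4)}\le K$ as functions of $(v,a)$. If $\chi=1$, suppose also that $\alpha\le K$ and that the columns of $\theta_1$ have norm at most $K\sqrt n$. Then for $t\le T$,*
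$$\mathbb E\big|\mathbf{train}_t-\mathbb E\Psi(v^*_t,\bar a_t,z)\big|+\mathbb E\big|\mathbf{test}_t-\mathbb E\Psi(u^*_t,\bar a_t,z)\big|\le C\varepsilon .$$

**Example 5.2 (Mean-field networks [22]).** Take $D$ hidden layers of width $L$:
$$v^{(1)}=\theta^\top x,\qquad v^{(j+1)}=L^{-1}W^{(j)}\sigma(v^{(j)}),\qquad\hat y=L^{-1}\langle w,\sigma(v^{(D)})\rangle .$$
Let $\Psi$ be the logistic loss of $\hat y$, let $\sigma$ be bounded with five bounded derivatives, and let the initial entries of $a=(W,w)$ be bounded. The mean-field learning rates correspond to $g=L\nabla_{v^{(1)}}\Psi$ and $f=(L^2\nabla_W\Psi,\ L\nabla_w\Psi)$. Backpropagation reads
$$b^{(D)}=\partial_{\hat y}\Psi\cdot w\odot\sigma'(v^{(D)}),\qquad b^{(j)}=\sigma'(v^{(j)})\odot L^{-1}W^{(j)\top}b^{(j+1)} .$$
Then $g=b^{(1)}$, and the coordinates of $f$ are $b_k^{(j+1)}\sigma(v_l^{(j)})$ and $\partial_{\hat y}\Psi\cdot\sigma(v_k^{(D)})$.

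Going down from the top layer shows that all entries of $a_t$ stay in an interval that does not depend on $L$. So we may cut them off smoothly outside that interval. Each function above is then built from bounded smooth functions of single coordinates by $O(D)$ rounds of products, averages and smooth scalar compositions. Its $\|\cdot\|_{(4)}$ norm is therefore bounded independently of $L$. **Theorem 5.1 holds with the same constant at every width**, including $L\asymp d$ and $L\gg n$.

### 5.2 When Does Decoupled Descent Decouple?

By Theorem 5.1, the gap of DD on general data is $\mathbb E\Psi(v_t^*,\bar a_t,z)-\mathbb E\Psi(u_t^*,\bar a_t,z)$, and it is caused entirely by $\rho(x)$. Set
$$\omega=\big\|\,\|x\|^2-1\big\|_{L^2}+\sqrt n\sup_{\|B\|_F\le1}\mathbb E\big|x^\top Bx-\operatorname{tr}B/d\big| .$$

**Theorem 5.3.** *Take $\chi=1$ in Theorem 5.1.*

1. *At every width, $\mathbb E|\mathbf{train}_t-\mathbf{test}_t|\le C(\varepsilon+\omega)$.*
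2. *There are data with $d=n$, $\|x\|=1$, $\mathbb Ex=0$, $\mathbb E\,xx^\top=\mathrm{Id}/d$ and $\delta\le6/n$, and a smooth bounded loss, for which pure DD satisfies $\mathbb E|\mathbf{train}_3-\mathbf{test}_3+\eta^2/4|=O(\eta^3+n^{-1/16})$ for $\eta\le1$.*

The Gaussian mixtures of [1] have $\delta=O(1/n)$ and $\omega=O(n^{-1/2})$ after conditioning on $\|x\|\le2$, an event that fails with exponentially small probability. So part 1 extends the train-test identity to all networks in Example 5.2. Part 2 bears on the question in [1] of why DD works only partly on whitened CIFAR-10 embeddings: even exact whitening can leave a gap that does not vanish with $n$.

### 5.3 Multi-Pass SGD With Batch Size One

Give each sample an independent rate-one Poisson clock. When clock $i$ rings, update
$$\theta\leftarrow\theta-\eta\,x_i\,g(\theta^\top x_i,a,z_i)^\top,\qquad a\leftarrow a-\frac\gamma nf(\theta^\top x_i,a,z_i).$$
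This is SGD with replacement, with time measured in epochs. Fix a time $s$ and split $[0,s]$ into $m$ equal intervals. Append to $z$ the indicators $\xi_t$ that its clock rings in interval $t$. Let $\mathsf{tr}_m$ and $\mathsf{te}_m$ be the two predictions of Theorem 5.1 at step $m+1$, for $\chi=0$, $g_t=\xi_tg$ and $f_t=\xi_tf$.

**Corollary 5.4.** *Let $\|x\|,\eta,\gamma,g,f,\Psi$ obey the bounds of Theorem 5.1 with a fixed $K$. Suppose that $\delta\to0$ and $\sup_n\mathbb E\|X\|_{\rm op}^p<\infty$ for all $p$. Then the errors of SGD at time $s$ satisfy*
$$\lim_{m\to\infty}\limsup_{n\to\infty}\ \mathbb E\big[|\mathbf{train}(s)-\mathsf{tr}_m|+|\mathbf{test}(s)-\mathsf{te}_m|\big]=0 .$$

The proof uses the time discretization of Fan and Wang [7], who treat independent coordinates and bounded width. The results of Sections 4 and 5 are proved in Appendix B.

## 6. Discussion And Conclusion

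For i.i.d. data in the standard scaling, a conditionally Gaussian state evolution holds for all labels and all algorithms (3.1) exactly when distinct samples are nearly orthogonal in the sense of (1.1).

**Limitations.** The number of steps, or of epochs, is fixed, and the exponent $1/16$ is not optimized. The nonlinearities are smooth and bounded. The update is linear on the parameter side, which excludes proximal steps and Adam. Hidden layers with weights of size $L^{-1/2}$ make $K$ polynomial in $L$, so they are covered only when $L$ is at most a small power of $1/\varepsilon$. For general $P$, the recursion involves $d\times d$ matrices.

**Future Directions.** Three problems remain open: hidden weights of size $L^{-1/2}$ at every width, a limit theory for $\delta\asymp1$, where Poisson terms should appear, and the long-time behavior of (3.2)–(3.4).

## Appendix A. Deferred Theory

### A.1 Notation

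Let $z,z',z''$ be fresh independent samples with features $x,x',x''$. The symbol $\mathbb E_z$ averages over $z$ alone.

**Poisson sample size.** Until the end of Section A.7, the training set $S$ has $N\sim\mathrm{Poisson}(n)$ points, and all normalizations still use $n$. Write $D_zf=f(S+z)-f(S)$. We use the Mecke formula and the Poincaré inequality [23, Theorems 4.1 and 18.7]. For integrable $w$ and square-integrable vector-valued $f$, they state that
$$\mathbb E\sum_iw(z_i,S-z_i)=n\,\mathbb E\,w(z,S),\qquad\mathbb E\|f-\mathbb Ef\|^2\le n\,\mathbb E\|D_zf\|^2 .$$

**Constants.** $C$ denotes $K^c$, and $\Gamma$ denotes $(K+\|X\|_{\rm op}+N/n)^c$, where $c$ depends only on $T$ and may grow from line to line. We take $p(T)$ larger than the finitely many exponents that occur. Splitting $S$ into $\lceil N/n\rceil$ blocks of at most $n$ points shows that $\mathbb E\Gamma\le C$. The letters $U,V$ denote $d\times d$ matrices of operator norm at most one. They may depend on $S$ and on indices, but never on fresh samples.

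**Averages.** We write $\operatorname{av}Y_l$ for $\sum_l\lambda_lY_l$, where $\lambda$ is a *deterministic* probability vector on indices or tuples of indices. It may change from line to line. By Jensen's inequality, a moment bound that is uniform in $l$ passes to $\operatorname{av}Y_l$. This is why $|\mathcal I|$ never appears. For nonnegative quantities, iterating $T$ times gives the *causal Gronwall bound*
$$Y_k\le b_k+\Gamma\operatorname*{av}_{\tau(l)<\tau(k)}Y_l\ \text{ for all }k\quad\Longrightarrow\quad Y_k\le\Gamma\operatorname*{av}_{\tau(l)\le\tau(k)}b_l ,$$
and the same holds with $C$ in place of $\Gamma$.

An array is *tame* if $\|B_{kl}\|_{\rm op}\le\Gamma\lambda_{kl}$ for a deterministic $\lambda\ge0$ with row sums at most one. The arrays $A$ and $\nabla G=(\partial_lG_k)$ are tame, as are sums and products of tame arrays. If $B$ is tame and strictly causal, then $(\mathrm{Id}-B)^{-1}=\sum_{j<T}B^j$ is tame.

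**Smoothness.** For $j\le4$, the Leibniz rule gives $\|\varphi\psi\|_{(j)}\le C\|\varphi\|_{(j)}\|\psi\|_{(j)}$. The chain rule gives $\|\varphi(u+w(u,z),z)\|_{(j)}\le C\|\varphi\|_{(j)}$ when $\max_k\|w_k\|_{(j)}\le C$. By induction on time, (3.2) therefore yields $\|F_k\|_{(4)}\le C$ for any deterministic strictly causal $R$ with $\|R\|_*\le C$. The same induction bounds $\|R\|_*$, $\|J\|_*$, $\|\Sigma_{kl}\|_{\rm op}$ and $\|\Omega_{kl}\|_{\rm op}$ in Definition 3.2 by $C$.

### A.2 Consequences Of Near-Orthogonality

**Lemma A.1.**

(a) *For a fixed matrix $B$, $n\,\mathbb E\|Bx\|^2\le K^2\|B\|_F^2$. For a random vector $w$, $\|n\,\mathbb E[xw^\top]\|_F^2\le K^2n\,\mathbb E\|w\|^2$. In particular, $\|n\,\mathbb E[w\,xx^\top]\|_F^2\le K^4n\,\mathbb Ew^2$ for scalar $w$.*

(b) *$n\,\mathbb E_{z,z'}\langle x,Ux'\rangle^4\le\delta\le K^8$.*

(c) *$\mathbb E_z\|XUx\|_4^4\le\Gamma\sqrt\delta$.*

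*Proof.* We have $\|n\,\mathbb E\,xx^\top\|_{\rm op}\le K^2$ by Assumption 3.1(1) and Jensen's inequality. This gives the first claim of (a). The second follows from Cauchy–Schwarz, applied to each column.

Put $\mu=\mathbb E\,x^{\otimes4}$, so that $\|\mu\|^2=\delta/n$. Then $\mathbb E\langle x,Ux'\rangle^4=\langle\mu,U^{\otimes4}\mu\rangle\le\delta/n$. Also $\delta\le K^4n\,\mathbb E\langle x,x'\rangle^2\le K^8$. This proves (b).

For (c), put $v_j=U^\top x_j$. Each row of their Gram matrix has Euclidean norm at most $\|X\|_{\rm op}^2$. Hence
$$\mathbb E_z\|XUx\|_4^4=\Big\langle\sum_jv_j^{\otimes4},\mu\Big\rangle\le\Big(\sum_{i,j}\langle v_i,v_j\rangle^4\Big)^{1/2}\|\mu\|\le\|X\|_{\rm op}^4\sqrt{N\delta/n}.\qquad\square$$

### A.3 Adding One Sample

Put $h_j=\theta^\top x_j$, $u=\theta^\top x$ and $u'=\theta^\top x'$. Define the tame arrays
$$\hat J_{kl}=\sum_j\partial_lG_k(h_j,z_j)\,x_jx_j^\top,\qquad\hat R=(\mathrm{Id}-A\hat J)^{-1}A=A+A\hat J\hat R .$$
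A superscript $z$ refers to training on $S+z$. Adding a row raises $\|X\|_{\rm op}$ by at most $K$, so $\hat R^z$ is also tame. Let
$$h^z=(\theta^z)^\top x,\qquad G^z=G(h^z,z),\qquad\Delta=\theta^z-\theta,\qquad\tilde\Delta=\hat R\,(xG^z).$$

**Lemma A.2.** *We have $\|\Delta_k\|\le\Gamma$ and $\mathbb E_z\|\Delta_k-\tilde\Delta_k\|^2\le\Gamma\sqrt\delta$. Moreover, if $\|\varphi\|_{(2)}\le1$, then $D_z\varphi(\theta^\top x',z')=\kappa(z,z')+e(z,z')$, where*
$$\kappa(z,z')=\sum_{l,m}\partial_l\varphi(u',z')\,G_m^z\;x'^\top\hat R_{lm}x,\qquad\mathbb E_z\Big[\sum_je(z,z_j)^2+n\,\mathbb E_{z'}e(z,z')^2\Big]\le\Gamma\sqrt\delta .$$

Since $\hat R$ is tame, we may write
$$\kappa(z,z')=\Gamma\operatorname{av}\ b(z)\,b'(z')\,\langle x',Ux\rangle,\tag{A.1}$$
with functions $|b|,|b'|\le1$ that may depend on $S$ and on the averaged indices.

*Proof.* Subtracting the two instances of (3.1) gives
$$\Delta=A\Big(xG^z+\sum_jx_j\big[G(h_j+\Delta^\top x_j,z_j)-G(h_j,z_j)\big]\Big).$$
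So $\|\Delta_k\|\le C+\Gamma\operatorname{av}_{\tau(l)<\tau(k)}\|\Delta_l\|$, and Gronwall gives $\|\Delta_k\|\le\Gamma$.

Next, $\tilde\Delta=A(xG^z+\hat J\tilde\Delta)$. Subtract this from the display, insert $G(h_j+\tilde\Delta^\top x_j,z_j)$, and expand that term to first order at $h_j$. The remainder at sample $j$ is at most $K\operatorname{av}\langle\tilde\Delta_l,x_j\rangle^2$. Therefore
$$\|\Delta_k-\tilde\Delta_k\|\le\Gamma\operatorname*{av}_{\tau(l)<\tau(k)}\|\Delta_l-\tilde\Delta_l\|+\Gamma\operatorname{av}\|X\tilde\Delta_l\|_4^2 .$$
As $|G^z_m|\le K$, we have $\|X\tilde\Delta_l\|_4\le\Gamma\operatorname{av}\|XUx\|_4$. Gronwall and Lemma A.1(c) give the second claim.

Finally, Taylor's theorem gives
$$|e(z,z')|\le\operatorname{av}|\langle\Delta_l-\tilde\Delta_l,x'\rangle|+\Gamma\operatorname{av}\langle Ux,x'\rangle^2 .$$
Square this, and either sum over $z'=z_j$ or apply $n\,\mathbb E_{z'}$. The first term is controlled by the second claim. The other is controlled by Lemma A.1(c) and (b), respectively. $\square$

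### A.4 Self-Averaging

Define
$$Q_\varphi=n\,\mathbb E_z[\varphi(u,z)\,xx^\top],\qquad B_\varphi=n\,\mathbb E_z[\varphi(u,z)\,x].$$
If $|\varphi|\le1$, then $\|Q_\varphi\|_{\rm op}\le K^2$ and $\|Q_\varphi\|_F^2\le K^4n$.

**Lemma A.3.** *Let $\|\varphi\|_{(2)}\le1$.*

(a) *The variances of $n^{-1}\sum_j\varphi(h_j,z_j)$ and $\mathbb E_z\varphi(u,z)$ are at most $C(\sqrt\delta+1/n)$.*

(b) *$\mathbb E\|Q_\varphi-\mathbb EQ_\varphi\|_F^2\le Cn\sqrt\delta$.*

(c) *If $\|\varphi\|_{(3)}\le1$, then $\mathbb E\big\|B_\varphi-\mathbb EB_\varphi-\sum_l(\mathbb EQ_{\partial_l\varphi})(\theta_l-\mathbb E\theta_l)\big\|^2\le Cn\,\delta^{1/4}$.*

*Proof.* Each part uses the Poincaré inequality and Lemma A.2.

(a) The difference $D_z$ of the train average is $n^{-1}\varphi(h^z,z)+n^{-1}\sum_j(\kappa+e)(z,z_j)$. By (A.1), the $\kappa$ part is at most $\operatorname{av}|\langle v,x\rangle|$, where $v$ depends on $S$ and $\|v\|\le\Gamma/\sqrt n$. The square of the $e$ part is at most $Nn^{-2}\sum_je(z,z_j)^2$. So $n\,\mathbb E_z(D_z)^2\le\Gamma(1/n+\sqrt\delta)$. For the test average, replace $n^{-1}\sum_j$ by $\mathbb E_{z'}$.

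(b) We have $D_zQ_\varphi=n\,\mathbb E_{z'}[(\kappa+e)\,x'x'^\top]$. By Lemma A.1(a), the $e$ part has $\mathbb E_z\|\cdot\|_F^2\le\Gamma\sqrt\delta$. For the $\kappa$ part, use (A.1) and put $W=U(n\,\mathbb E\,xx^\top)U^\top$. Then
$$\begin{aligned}\mathbb E_z\big\|n\,\mathbb E_{z'}[b'(z')\langle x',Ux\rangle\,x'x'^\top]\big\|_F^2&=n\,\mathbb E_{z',z''}\big[b'(z')b'(z'')\langle x',x''\rangle^2\,x'^\top Wx''\big]\\&\le\sqrt\delta\,\big(n\,\mathbb E_{z',z''}(x'^\top Wx'')^2\big)^{1/2}\le C\sqrt\delta .\end{aligned}$$

(c) Write $Q_l=Q_{\partial_l\varphi}$. The difference $D_z$ of $B_\varphi-\sum_l(\mathbb EQ_l)\theta_l$ equals
$$\sum_l(Q_l-\mathbb EQ_l)\tilde\Delta_l+\sum_l(\mathbb EQ_l)(\tilde\Delta_l-\Delta_l)+n\,\mathbb E_{z'}[e\,x'] .$$
The last two terms have $\mathbb E_z\|\cdot\|^2\le\Gamma\sqrt\delta$. For the first, note that $\sum_l\|\partial_l\varphi\|_{(2)}\le1$, and put $\varphi_l=\partial_l\varphi/\|\partial_l\varphi\|_{(2)}$. By Lemma A.1(a), its $\mathbb E_z\|\cdot\|^2$ is at most $\Gamma\operatorname{av}Y_l$, where $Y_l=n^{-1}\|Q_{\varphi_l}-\mathbb EQ_{\varphi_l}\|_F^2\le C$. Part (b) gives $\mathbb E[\Gamma Y_l]\le C(\mathbb EY_l)^{1/2}\le C\delta^{1/4}$. $\square$

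### A.5 The Response

Let $\bar R=\mathbb E\hat R$.

**Lemma A.4.** *There is a deterministic $\lambda\ge0$ with row sums at most one such that, for every deterministic matrix $B$,*
$$\big\|x'^\top(\hat R_{kl}-\bar R_{kl})Bx'\big\|_{L^2}\le C\lambda_{kl}\,\delta^{1/4}\,\|B\|_{\rm op}.$$

*Proof.* Assume $\|B\|_{\rm op}\le1$ and put $\mathcal E=\hat J^z-\hat J$. The resolvent identity reads
$$\hat R^z-\hat R=\hat R\mathcal E\hat R^z=\hat R\mathcal E\hat R+\hat R\mathcal E\hat R^z\mathcal E\hat R .\tag{A.2}$$
Apply Lemma A.2 to $\partial_lG_k/\|\partial_lG_k\|_{(2)}$. It shows that $\mathcal E_{kl}$ is $\|\partial_lG_k\|_{(2)}$ times a symmetric matrix of the form
$$E=b\,xx^\top+X^\top\operatorname{diag}(w)X,\qquad|b|\le1,\qquad w_j=\kappa_j+e_j,\tag{A.3}$$
where $\kappa_j=\kappa(z,z_j)$ and $e_j=e(z,z_j)$. By that lemma and (A.1), for every $c\in\mathbb R^N$ not depending on $z$,
$$\|w\|_2\le\Gamma,\qquad\mathbb E_z\|e\|_2^2\le\Gamma\sqrt\delta,\qquad n\,\mathbb E_z\langle c,\kappa\rangle^2\le\Gamma\|c\|_2^2 .\tag{A.4}$$

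Expand the block products in (A.2), and bound the blocks of $\hat R^z$ by their norms. This gives
$$|D_z\,x'^\top\hat R_{kl}Bx'|\le\Gamma\lambda_{kl}\operatorname{av}\big(|x'^\top UEVx'|+\|EVx'\|^2\big),$$
with $\lambda$ independent of $B$. By the Poincaré inequality for fixed $z'$, it suffices to prove
$$n\,\mathbb E_{z,z'}\big[(x'^\top UEVx')^2+\|EVx'\|^4\big]\le\Gamma\sqrt\delta .$$
For the rank-one part of $E$, this is Lemma A.1(b) together with Cauchy–Schwarz.

For the diagonal part, put $q=XVx'$ and $\tilde q=XU^\top x'$. Both vectors satisfy
$$\|q\|_2\le\Gamma,\qquad n\,\mathbb E_{z'}(q_j^2+q_j^4)\le C,\qquad\mathbb E_{z'}\|q\|_4^4\le\Gamma\sqrt\delta .$$
Given $S$, they depend only on $z'$, while $\kappa$ and $e$ depend only on $z$. So (A.4) and Cauchy–Schwarz give
$$\begin{aligned}n\,\mathbb E_{z,z'}\Big(\sum_j\tilde q_jq_j\kappa_j\Big)^2&\le\Gamma\,\mathbb E_{z'}\sum_j\tilde q_j^2q_j^2\le\Gamma\sqrt\delta,\\ n\,\mathbb E_{z,z'}\Big(\sum_j\tilde q_jq_je_j\Big)^2&\le\Gamma\sum_j\mathbb E_ze_j^2\cdot n\,\mathbb E_{z'}q_j^2\le\Gamma\sqrt\delta,\\ n\,\mathbb E_{z,z'}\Big(\sum_jw_j^2q_j^2\Big)^2&\le\Gamma\sum_jn\,\mathbb E_z(\kappa_j^2+e_j^2)\cdot\mathbb E_{z'}q_j^4\le\Gamma\sqrt\delta .\end{aligned}$$
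These are the required bounds. $\square$

Put $\bar r=x^\top\bar Rx$, and let $\bar h,\bar F$ be the functions defined by (3.2) with $\bar R$ in place of $R$. Define the deterministic objects
$$\bar J_{kl}=\mathbb EQ_{\partial_l\bar F_k},\quad\bar\Sigma_{kl}=\mathbb EQ_{\bar F_k\bar F_l},\quad\tilde R=(\mathrm{Id}-A\bar J)^{-1}A,\quad\bar\Omega=\tilde R\bar\Sigma\tilde R^\top,\quad\bar M=\mathbb E\theta .$$
They obey the same norm bounds as their counterparts in Section A.1. For an array, put $|B|=n^{-1/2}\max_k\sum_l\|B_{kl}\|_F$. Then $|B_1BB_2|\le\|B_1\|_*\,|B|\,\|B_2\|_*$.

**Lemma A.5.** *We have $\|h_k^z-\bar h_k(u,z)\|_{L^2}\le C\delta^{1/4}$, and hence $\|G_k^z-\bar F_k(u,z)\|_{L^2}\le C\delta^{1/4}$. Moreover, $|\bar R-\tilde R|\le C\delta^{1/4}$.*

*Proof.* Put $\hat r=x^\top\hat Rx$. Then
$$h^z=u+\bar r\,G(h^z,z)+(\hat r-\bar r)G^z+(\Delta-\tilde\Delta)^\top x .$$
By Lemmas A.4 and A.2, each coordinate of the last two terms has $L^2$ norm at most $C\delta^{1/4}$. Subtracting the equation for $\bar h$ and applying Gronwall gives the first claim.

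Call an array *negligible* if $\|B_{kl}\|_{\rm op}\le\Gamma\lambda_{kl}Y_{kl}$, with $\lambda$ as for tame arrays and $\|Y_{kl}\|_{L^2}\le\delta^{1/4}$. This property is preserved under multiplication by tame arrays on either side. We have shown that $\hat r-\bar r$ and $\nabla G(h^z,z)-\nabla G(\bar h,z)$ are negligible.

Consider the array of row vectors $y=(x^\top\hat R^z_{kl})$. Let $\mathcal E^{\rm d}$ be the part of $\mathcal E$ coming from the diagonal term in (A.3). By (A.2),
$$y=x^\top\hat R+\hat r\,\nabla G(h^z,z)\,y+x^\top\hat R\,\mathcal E^{\rm d}\hat R^z .$$
The last term is negligible. Indeed, (A.1) gives
$$\|\operatorname{diag}(w)XUx\|_2\le\Gamma\operatorname{av}\|XVx\|_4\|XUx\|_4+\Gamma\|e\|_2,$$
and Lemma A.1(c) and (A.4) apply. Up to negligible arrays, we thus have $y=x^\top\hat R+\bar r\,\nabla G(\bar h,z)\,y$, and so
$$\nabla G(h^z,z)\,y=\nabla G(\bar h,z)\big(\mathrm{Id}-\bar r\,\nabla G(\bar h,z)\big)^{-1}x^\top\hat R=\nabla\bar F(u,z)\,x^\top\hat R .$$

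The Mecke formula gives $\mathbb E[\hat J\hat R]=n\,\mathbb E[x\,\nabla G(h^z,z)\,y]$. Put $Q=(Q_{\partial_l\bar F_k})$. Lemma A.1(a), applied conditionally on $S$, yields $|\mathbb E[\hat J\hat R]-\mathbb E[Q\hat R]|\le C\delta^{1/4}$. Lemma A.3(b) yields $|\mathbb E[Q\hat R]-\bar J\bar R|\le C\delta^{1/4}$. Finally, $\bar R=A+A\,\mathbb E[\hat J\hat R]$, so
$$\bar R-\tilde R=\tilde R\big(\mathbb E[\hat J\hat R]-\bar J\bar R\big).\qquad\square$$

### A.6 Conditional Gaussianity

**Lemma A.6.** *Each component of $\bar M-\theta^0-A\,n\,\mathbb E[x\bar F(u,z)]$ has norm at most $C\varepsilon^2\sqrt n$. If $\bar u\sim\mathcal N(\bar M^\top x,\ x^\top\bar\Omega x)$ given $z$, then*
$$\big\|\mathbb E[\varphi(u,z)\mid z]-\mathbb E[\varphi(\bar u,z)\mid z]\big\|_{L^2}\le C\varepsilon\,\|\varphi\|_{(3)} .$$

*Proof.* **Step 1: linearization.** Let $\Xi=\sum_jx_jG(h_j,z_j)-n\,\mathbb E_z[xG^z]$. For every bounded $f(S)$, the Mecke formula gives
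$$\mathbb E[f\,\Xi_m]=n\,\mathbb E[x\,G_m^z\,D_zf].\tag{A.5}$$
In particular, $\mathbb E\,\Xi=0$. We have $\theta=\theta^0+A(\Xi+n\,\mathbb E_z[xG^z])$. By Lemmas A.5 and A.1(a), $n\,\mathbb E_z[xG_m^z]$ is within $C\delta^{1/4}\sqrt n$ of $B_{\bar F_m}$ in $L^2$. Taking expectations proves the first claim.

Centering and applying Lemma A.3(c) gives $\theta-\bar M=A\Xi+A\bar J(\theta-\bar M)$, up to an error whose components have $L^2$ norm at most $C\delta^{1/8}\sqrt n$. Solving this linear equation,
$$\big\|\theta_k-\bar M_k-(\tilde R\,\Xi)_k\big\|_{L^2}\le C\varepsilon^2\sqrt n .\tag{A.6}$$

**Step 2: Stein's identity.** Let $\|\psi\|_{(2)}\le1$, and let $\kappa,e$ be given by Lemma A.2 for $\psi$. Write $\approx$ for equality up to $C\varepsilon^2$. By (A.6), Lemma A.1(a) and (A.5),
$$\mathbb E\big[(u'_k-\langle\bar M_k,x'\rangle)\,\psi(u',z')\big]\approx\sum_mn\,\mathbb E\big[(x'^\top\tilde R_{km}x)\,G_m^z\,(\kappa+e)\big].$$
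The $e$ part is at most $C\delta^{1/4}$, by Cauchy–Schwarz and $n\,\mathbb E\langle x',Ux\rangle^2\le C$. The $\kappa$ part equals
$$\sum_{l,j,m}n\,\mathbb E\big[\partial_l\psi(u',z')\,(x'^\top\hat R_{lj}x)\,G_j^zG_m^z\,(x^\top\tilde R_{km}^\top x')\big].$$
We make four replacements in this sum, each at cost at most $C\delta^{1/4}$.

1. Replace $G_j^zG_m^z$ by $(\bar F_j\bar F_m)(u,z)$. To bound the cost, integrate first over $z'$ using $n\,\mathbb E_{z'}|\langle x',Ux\rangle\langle x',Vx\rangle|\le C$, and then apply Lemma A.5. The summand becomes $\mathbb E[\partial_l\psi\;x'^\top\hat R_{lj}\,Q_{\bar F_j\bar F_m}\tilde R_{km}^\top x']$.
2. Replace $Q_{\bar F_j\bar F_m}$ by $\bar\Sigma_{jm}$, using Lemmas A.3(b) and A.1(a).
3. Replace $\hat R_{lj}$ by $\bar R_{lj}$, using Lemma A.4 with $B=\bar\Sigma_{jm}\tilde R_{km}^\top$.
4. Replace $\bar R_{lj}$ by $\tilde R_{lj}$, using Lemmas A.5 and A.1(a).

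Dropping the primes, we conclude that for all $\psi$,
$$\Big|\mathbb E\big[(u_k-\langle\bar M_k,x\rangle)\,\psi(u,z)\big]-\sum_l\mathbb E\big[(x^\top\bar\Omega_{kl}x)\,\partial_l\psi(u,z)\big]\Big|\le C\varepsilon^2\|\psi\|_{(2)} .\tag{A.7}$$

**Step 3: interpolation.** Take $\bar u$ independent of $u$ given $z$. Put $\nu=\bar M^\top x$ and $u(s)=\nu+\sqrt s\,(u-\nu)+\sqrt{1-s}\,(\bar u-\nu)$. Let $\psi_k(u,z)=\mathbb E[\partial_k\varphi(u(s),z)\mid u,z]$, so that $\sum_k\|\psi_k\|_{(2)}\le\|\varphi\|_{(3)}$. Gaussian integration by parts in $\bar u$ gives
$$\frac d{ds}\mathbb E\varphi(u(s),z)=\frac1{2\sqrt s}\sum_k\mathbb E\Big[(u_k-\nu_k)\psi_k-\sum_l(x^\top\bar\Omega_{kl}x)\,\partial_l\psi_k\Big].$$
Integrating and using (A.7) gives $|\mathbb E\varphi(u,z)-\mathbb E\varphi(\bar u,z)|\le C\varepsilon^2\|\varphi\|_{(3)}$.

Multiplying $\varphi$ by a sign depending on $z$ does not change its norm. So the same bound holds for the $L^1$ distance between the two conditional expectations. That difference is bounded by $2\|\varphi\|_{(3)}$, and the $L^2$ bound follows. $\square$

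### A.7 The Proof Of Theorem 3.3

We compare $(\bar M,\tilde R,\bar\Omega)$ with the solution of Definition 3.2. Put
$$\beta_t=\varepsilon+n^{-1/2}\max_{\tau(k)\le t}\Big(\|\bar M_k-M_k\|+\sum_l\|\tilde R_{kl}-R_{kl}\|_F+\max_{\tau(l)\le t}\|\bar\Omega_{kl}-\Omega_{kl}\|_F\Big).$$
Strict causality gives $\beta_1=\varepsilon$. We show that $\beta_{t+1}\le C\beta_t$. In the next two paragraphs, all indices have time at most $t$.

**Comparing the fields.** Gaussian interpolation bounds $|\mathbb E[\varphi(\bar u,z)-\varphi(u^*,z)\mid z]|$ by
$$\sum_k\sup|\partial_k\varphi|\;|\langle\bar M_k-M_k,x\rangle|+\frac12\sum_{k,l}\sup|\partial_k\partial_l\varphi|\;|x^\top(\bar\Omega_{kl}-\Omega_{kl})x| .$$
Together with Lemmas A.1(a) and A.6, this shows that for $\varphi$ depending on times at most $t$,
$$\big\|\mathbb E[\varphi(u,z)\mid z]-\mathbb E[\varphi(u^*,z)\mid z]\big\|_{L^2}\le C\beta_t\|\varphi\|_{(3)} .\tag{A.8}$$

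**Comparing the functions.** Put $r=x^\top Rx$. Lemmas A.5 and A.1(a) give $\sum_l\|\bar r_{kl}-r_{kl}\|_{L^2}\le C\beta_t$. At a common argument,
$$\bar h-h=(\bar r-r)\,G(\bar h,z)+r\big(G(\bar h,z)-G(h,z)\big).$$
Apply Gronwall to this identity, and then telescope the formula $\nabla F=\sum_{j<T}\nabla G(h,z)\,(r\nabla G(h,z))^j$. With suprema over the common argument, we obtain
$$\big\|\sup|\bar h_k-h_k|\big\|_{L^2}+\big\|\sup|\bar F_k-F_k|\big\|_{L^2}+\sum_l\big\|\sup|\partial_l\bar F_k-\partial_lF_k|\big\|_{L^2}\le C\beta_t .\tag{A.9}$$

**Closing the induction.** Use (A.9) to replace $\bar F$ by $F$, apply (A.8) to $F_k$, $F_kF_l$ and $\partial_lF_k$, and then use Lemma A.1(a). For $\tau(k),\tau(l)\le t$, this gives
$$\big\|n\,\mathbb E[x\bar F_k(u,z)]-n\,\mathbb E[xF_k(u^*,z)]\big\|+\|\bar\Sigma_{kl}-\Sigma_{kl}\|_F+\sum_m\|\bar J_{km}-J_{km}\|_F\le C\beta_t\sqrt n .$$
Now use the first claim of Lemma A.6 and the identities
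$$\tilde R-R=\tilde R(\bar J-J)R,\qquad\bar\Omega-\Omega=\tilde R\bar\Sigma\tilde R^\top-R\Sigma R^\top .$$
By strict causality, their entries up to time $t+1$ are controlled by the differences just bounded. So $\beta_{t+1}\le C\beta_t$, and $\beta_T\le C\varepsilon$.

**The two averages.** By (A.8), the mean of the test average is within $C\varepsilon$ of $\mathbb E\varphi(u^*,z)$. By the Mecke formula, the mean of the train average is $\mathbb E\varphi(h^z,z)$. Lemma A.5, (A.9) and (A.8) replace $h^z$ successively by $\bar h(u,z)$, $h(u,z)$ and $h^*$, at total cost $C\varepsilon$. Lemma A.3(a) bounds both variances. This proves the theorem for a Poisson sample size.

**Fixed sample size.** Take the first $n$ and the first $N$ terms of one i.i.d. sequence, and compute $\Gamma$ from the larger set. The extra samples contribute vectors of norm at most $\Gamma\sqrt{|N-n|}$ to the sum in (3.1). By Gronwall, each $\theta_k$ changes by at most $\Gamma\sqrt{|N-n|}$. So both averages change by at most $\Gamma\sqrt{|N-n|/n}$, whose $L^2$ norm is at most $Cn^{-1/4}\le C\varepsilon$. $\square$

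### A.8 The Proof Of Theorem 3.4

Given $z$, the characteristic function of $\langle\theta,x\rangle$ is
$$\Phi(s)=(1-q(s)/n)^n,\qquad q(s)=n\,\mathbb E_{z'}\big[1-\cos(s\langle x,x'\rangle)\big].$$
Take $s=K^{-2}$. Then $4q(s)\le2$ and $q(2s)\le2$. For $|w|\le1$,
$$4(1-\cos w)-(1-\cos2w)=2(1-\cos w)^2\ge\tfrac29w^4 .$$
It follows that
$$\Phi(2s)-\Phi(s)^4\ge e^{-q(2s)}-e^{-4q(s)}-O(1/n)\ge\tfrac29e^{-2}K^{-8}\,n\,\mathbb E_{z'}\langle x,x'\rangle^4-O(1/n).$$

The conditional characteristic function $\Phi^*$ of $u^*$ is Gaussian, so $|\Phi^*(2s)|=|\Phi^*(s)|^4$. The left side above is therefore at most $|\Phi(2s)-\Phi^*(2s)|+4|\Phi(s)-\Phi^*(s)|$. Averaging over $z$, some $s'\in\{s,2s\}$ has
$$\mathbb E|\Phi(s')-\Phi^*(s')|\ge\tfrac2{45}e^{-2}K^{-8}\delta-O(1/n).$$
Take $\varphi(u,z)=\frac14\operatorname{Re}(\zeta(z)e^{\mathrm is'u})$, where $|\zeta|=1$ and $\zeta\cdot(\Phi(s')-\Phi^*(s'))\ge0$. $\square$

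## Appendix B. Deferred Applications

### B.1 The Proof Of Corollary 4.1

Put $B=(\mathrm{Id}+RJ)^{-1}$. The algorithm has the form (3.1) with initial term $B\theta^0$, with $A=BR$, and with $G(h,z)=F(u,z)$, where $u=u(h,z)$ solves $u=h-(x^\top Rx)F(u,z)$. By Section A.1, $\|A\|_*$ and $\|G_k\|_{(4)}$ are at most $C$.

We have $A+AJR=B(\mathrm{Id}+RJ)R=R$. Equation (3.2) is solved by $h=u+(x^\top Rx)F(u,z)$, so it returns the prescribed $F$. The equation for $M$ in the corollary is equivalent to the one in (3.4). So the given objects are the state evolution of this algorithm. Apply Theorem 3.3 to $\varphi(u(h,z),z)$ for the train average and to $\varphi$ for the test average. $\square$

### B.2 The Proof Of Theorem 5.1

As in [1], we first freeze the empirical averages. Replace $a_t$ and $H_t$ in (5.1) by $\bar a_t$ and the diagonal blocks $\bar H_t$ of $\bar H$, which (5.2) defines recursively. Put $B=(\mathrm{Id}+\chi\alpha r^0\bar H)^{-1}$. The frozen algorithm has the form (3.1) with initial term $B\theta^0$, with $A=Br^0$, and with $G(h,z)=g(v,z)$, where $v=h-\chi r^0g(v,z)$. It satisfies Assumption 3.1(2) with $C$ in place of $K$. Multiplying (3.4) by $B^{-1}$ shows that its state evolution is (5.2). So Theorem 3.3 proves the claim for the frozen algorithm.

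Let $Y$ range over the deviations of the frozen train averages from their predictions, for the test functions $f_{t,k}$ and $\partial_lg_{t,k}/\|\partial_lg_{t,k}\|_{(3)}$. Theorem 3.3 gives $\|Y\|_{L^2}\le C\varepsilon$. Mark frozen iterates by a prime. We claim that each of
$$\frac{\|\theta_{t,k}-\theta'_{t,k}\|}{\sqrt n},\qquad|a_{t,k}-\bar a_{t,k}|,\qquad\Big(\frac1n\sum_i(v_{t,i,k}-v'_{t,i,k})^2\Big)^{1/2},\qquad\sum_l|H_{t,kl}-\bar H_{t,kl}|$$
is at most $\Gamma\operatorname{av}|Y|$.

The first two vanish at $t=1$. Subtract the frozen equations from (5.1). The third quantity is at most $\Gamma$ times an average of the first at time $t$ and of earlier quantities. The fourth is at most $C$ times an average of the second, the third and $|Y|$, because $\sum_l\|\partial_lg_{t,k}\|_{(3)}\le K$. The first two at time $t+1$ are at most $\Gamma$ times an average of $|Y|$ and of all four at time $t$. When $\chi=1$, this last step also uses $\|\theta_{t,k}\|\le\Gamma\sqrt n$, which follows directly from (5.1). The claim follows by induction.

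Freezing therefore changes both errors by at most $\Gamma\operatorname{av}|Y|$, whose mean is at most $C\varepsilon$. $\square$

### B.3 The Proof Of Theorem 5.3

**Part 1.** Equation (5.2) gives $\nabla F=\nabla g+\nabla g\,\rho\,\nabla F$. Since $\alpha=n/d$, it also gives
$$\rho(x)=(\|x\|^2-1)\,r^0+x^\top r^0(J-\alpha\bar H)R\,x,$$
$$J-\alpha\bar H=n\,\mathbb E\big[\nabla g\,(xx^\top-\mathrm{Id}/d)\big]+n\,\mathbb E\big[(\nabla g\,\rho\,\nabla F)\,xx^\top\big].$$
By duality, $\|n\,\mathbb E[w\,(xx^\top-\mathrm{Id}/d)]\|_F\le\omega\sqrt n\,\sup|w|$ for scalar $w$.

Put $\pi_t=\max_{\tau(k)\le t}\sum_l\|\rho_{kl}\|_{L^2}$. Then $\pi_1=0$. Lemma A.1(a) and the strict causality of $r^0$ give $\pi_{t+1}\le C(\omega+\pi_t)$. Hence each coordinate of $v^*-u^*=\rho\,g$ has $L^2$ norm at most $C\omega$, and Theorem 5.1 finishes the proof.

**Part 2.** Let $d=n$ be even, and let $y$ be uniform on $\{0,\pi/2\}$. Let $x$ be uniform on the unit sphere of the first $d/2$ coordinates if $y=0$, and of the last $d/2$ coordinates otherwise. The stated moment identities hold, and $\delta\le6/n$. The rows of $\sqrt n\,X$ are independent and sub-Gaussian, so Assumption 3.1(1) holds with a fixed $K$.

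Take $L=1$, $\theta_1=0$, $\Psi=1-\cos(v-y)$ and $g=\sin(v-y)$. Equation (5.2) gives $u_1^*=0$ and $\rho_{21}=\rho_{32}=0$. It also shows that $u_2^*$ and $u_3^*$ are $O(\eta)$ in $L^2$, uniformly in $n$, and that
$$\rho_{31}(x)=\eta^2\big(x^\top J_{22}x-\bar H_2\big),\qquad J_{22}=n\,\mathbb E[\cos(u_2^*-y)\,xx^\top],\qquad\bar H_2=\mathbb E\cos(u_2^*-y).$$
Replacing $u_2^*$ by zero and using Lemma A.1(a), we get $\rho_{31}=\eta^2(\cos y-\tfrac12)+O(\eta^3)$ in $L^2$. Since $v_3^*=u_3^*-\rho_{31}\sin y$, Taylor's theorem gives
$$\mathbb E\Psi(v_3^*,z)-\mathbb E\Psi(u_3^*,z)=\eta^2\,\mathbb E\big[(\cos y-\tfrac12)\sin^2y\big]+O(\eta^3)=-\frac{\eta^2}4+O(\eta^3).$$
Now apply Theorem 5.1. $\square$

### B.4 The Proof Of Corollary 5.4

Define a second process $(\theta',a')$ from the same clocks. It acts only on the first ring of each clock in each interval, and it evaluates $g$ and $f$ at its own state at the start of that interval. At the grid times, it is exactly (5.1) with $\chi=0$, $g_t=\xi_tg$ and $f_t=\xi_tf$.

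Condition on the data. At time $\sigma\le s$, put
$$\mathcal D(\sigma)=\max_kn^{-1}\,\mathbb E\|\theta_k-\theta'_k\|^2+\max_k\mathbb E(a_k-a_k')^2 .$$
Let $\Gamma_0$ denote a polynomial in $K$, $s$ and $\|X\|_{\rm op}$ that does not depend on $m$.

A ring of clock $i$ changes $\theta_k-\theta'_k$ by $x_iw_i$, for a predictable scalar $w_i$. Hence
$$\frac d{d\sigma}\mathbb E\|\theta_k-\theta_k'\|^2=\mathbb E\sum_i\big(2w_i\langle\theta_k-\theta_k',x_i\rangle+w_i^2\|x_i\|^2\big)\le\Gamma_0\Big(n\mathcal D+\mathbb E\sum_iw_i^2\Big).$$
The expected number of rings in one interval is $ns/m$. So the rings ignored by the second process contribute at most $\Gamma_0n/m$ to $\mathbb E\sum_iw_i^2$. For the same reason, within an interval $\theta_k'$ and $a_k'$ move by at most $\Gamma_0n/m$ and $\Gamma_0/m$ in mean square. The Lipschitz bound on $g$ then gives
$$\mathbb E\sum_iw_i^2\le\Gamma_0\,n\,(\mathcal D+1/m).$$

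The jumps of $a_k-a_k'$ have the form $w_i/n$, with the same bound on $\mathbb E\sum_iw_i^2$. So the derivative of $\mathbb E(a_k-a_k')^2$ is at most $\Gamma_0(\mathcal D+1/m)$. Gronwall's inequality gives $\mathcal D(s)\le e^{\Gamma_0}/m$.

Since $\|X\|_{\rm op}$ is tight and $\|\Psi\|_{(1)}\le K$, the errors of the two processes agree in $L^1$ as $m\to\infty$, uniformly in $n$. For each fixed $m$, Theorem 5.1 applies to the second process, and its error bound tends to zero. $\square$
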